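\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\qed}{\hfill $\diamondsuit$\vskip .2cm}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\Pb}{\bar{\mathcal P}_\rho}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sS}{{\mathsf S}}
\newcommand{\sK}{{\mathsf K}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{A Transience Criterion for Second-Class Particles and Variance
Bounds for Additive Functionals in Exclusion Processes with Arbitrary
Jump Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
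\maketitle

\begin{abstract}
Let an exclusion process on $\ZZ^d$ with summable translation-invariant
jump rates $p$ be in Bernoulli equilibrium at density $\rho$. With no
further assumption on $p$, we show that a second-class particle spends
finite expected time at its starting point if and only if the random walk
with rates $(1-\rho)p(x)+\rho p(-x)$ is transient. For $\rho\ne1/2$ this
follows from a comparison valid for all doubly stochastic rates on any
countable set: on every time interval $[0,t]$, the ratio of the expected
local times of the second-class particle and of the $p$-walk lies between
$C^{-1}$ and $C(1-2\rho)^{-2}$, where $C$ is an absolute constant. In this
generality the factor $(1-2\rho)^{-2}$ is optimal, and at $\rho=1/2$ the
criterion can fail without translation invariance. In the transient case,
additive functionals of all local mean-zero functions are diffusive and
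satisfy the invariance principle. The main tools are the monotonicity of
the resolvent and an average over the range of a single random walk.
\end{abstract}

\noindent{\sl Abbreviated title}: A Transience Criterion for Second-Class
Particles\\[.1cm]
{\sl AMS subject classifications}: Primary 60K35; secondary 60F17, 60J45.

\section{Introduction}

In an exclusion process, particles perform random walks on a countable set,
and a jump is cancelled whenever its target is occupied. We take the
process in its Bernoulli equilibrium of density $\rho$ and ask when the
occupation time of a site has variance of the diffusive order $t$. This is
the same as asking when a second-class particle is transient. Our aim is to
answer the question for every jump law on $\ZZ^d$ and every density.

For finite-range rates the answer was assembled case by case. Symmetric
rates were treated by Kipnis and Varadhan \cite{KV}, Kipnis \cite{K}, and
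Sethuraman and Xu \cite{SX}; mean-zero rates by Varadhan \cite{V} and
Sethuraman \cite{S00}; and rates with drift in $d\ge3$ by Sethuraman,
Varadhan and Yau \cite{SVY}. Sepp\"al\"ainen and Sethuraman \cite{SS}
proved transience, diffusive bounds and the invariance principle for rates
with drift in $d=1$ when $\rho\ne1/2$. They handled the totally asymmetric
nearest-neighbor model through last-passage percolation, and reached the
other models with the norm comparison of \cite{S03}. Bernardin \cite{B}
obtained diffusive bounds in $d=2$ for $\rho\ne1/2$. Superdiffusivity at
$\rho=1/2$ was shown in \cite{B} for $d=1$ and in \cite{S06} for $d=2$.
Beyond finite range, Bernardin, Gon\c{c}alves and Sethuraman \cite{BGS}
studied rates of order $|x|^{-d-\alpha}$. Among other results, they found
diffusive bounds for asymmetric rates of this form when $\rho\ne1/2$, apart
from exceptional values of $\alpha$. All these arguments depend on the
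dimension and on the particular form of the rates.

A second-class particle is the discrepancy between two coupled systems
which differ at one site. It follows the rates $p$ when it moves to an
empty site and the reversed rates when it moves to an occupied one. If its
surroundings were resampled at every instant, it would be a random walk
with rates $(1-\rho)p(x)+\rho p(-x)$. The surroundings are in fact strongly
correlated with its past, and this walk can give the wrong order for its
fluctuations \cite{LQSY}. We show that on $\ZZ^d$ the walk nevertheless
always decides transience correctly (Theorem \ref{criterion}). For
$\rho\ne1/2$ we also find the exact order of the occupation-time variance,
and for this neither a lattice nor translation invariance is needed
(Theorem \ref{comparison}).

The method is to expand the resolvent of an occupation variable in the
orthonormal basis of products of centered occupation variables, as in
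\cite{SVY}, \cite{LQSY}, \cite{B}. A combination of the linear and
quadratic coefficients turns out to solve the resolvent equation of a
single random walk, up to errors controlled by the Dirichlet form. The
difficulty is to separate the two coefficients. For this we use that the
resolvent is an increasing function of the configuration. Harris'
inequality then bounds block averages of its quadratic coefficients by
those of its linear and cubic ones. As the block we take the first $n$
sites visited by the random walk, which removes all dependence on the
geometry. No exactly solvable model enters the proof.

\section{Definitions and Results}

Let $V$ be a countable set and let $p(x,y)\ge0$ be jump rates on $V$ with
$p(x,x)=0$. We assume throughout that $p$ is {\it balanced}:
\[
c(x):=\sum_yp(x,y)=\sum_yp(y,x)>0\quad\mbox{for all }x,
\qquad \sup_xc(x)<\infty .
\]
Up to a time change and holding probabilities, this says that $p$ is doubly
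stochastic. The main example is the {\it translation-invariant} case, where
$V=\ZZ^d$, $p(x,y)=p(y-x)$ and $0<\sum_xp(x)<\infty$. Put
$p^*(x,y)=p(y,x)$, $\bar p=(p+p^*)/2$ and $a=(p-p^*)/2$. Then
$|a|\le\bar p$ and $\sum_ya(x,y)=0$.

The exclusion process $\eta(t)\in\{0,1\}^V$ has semigroup $T_t$. Its
generator acts on local functions, those which depend on finitely many
coordinates, by
\[
LF(\eta)=\sum_{x,y}p(x,y)\eta_x(1-\eta_y)\big(F(\eta^{x,y})-F(\eta)\big),
\]
where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ interchanged.
Fix $\rho\in(0,1)$, let $P_\rho$ be the Bernoulli product measure, and set
\[
\chi=\rho(1-\rho),\qquad b=1-2\rho .
\]
We use the following standard facts; see \cite[Chapters I, IV, VIII]{Lig}.
The measure $P_\rho$ is invariant, and local functions form a core for $L$
in $L^2(P_\rho)$. The adjoint $L^*$ generates the time-reversed process,
which is the exclusion process with rates $p^*$. The basic coupling
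preserves the coordinatewise order. We also use Harris' inequality: bounded
increasing functions have non-negative covariance under $P_\rho$.
Expectation under $P_\rho$, and for the stationary process, is written
$E_\rho$.

Start two processes in the basic coupling from configurations which differ
at $x$ and are equal, with law $P_\rho$, elsewhere. Call the resulting
measure $\Pb^x$. The processes differ at exactly one site $R(t)$, the
second-class particle, which jumps from $y$ to $z$ at rate
$p(y,z)(1-\eta_z)+p(z,y)\eta_z$. Conditioning on $\eta_x(0)$ gives the
well-known identity
\begin{equation}\label{twopoint}
E_\rho[(\eta_x(0)-\rho)(\eta_y(t)-\rho)]=\chi\,\Pb^x[R(t)=y].
\end{equation}
Fix a site $o$, the origin when $V=\ZZ^d$. Let $X(t)$ be the random walk
with rates $p$, and $P^x$ its law when $X(0)=x$. Define
\[
\tau_R(t)=\int_0^t\Pb^o[R(s)=o]\,ds,\qquad
\tau_X(t)=\int_0^tP^o[X(s)=o]\,ds .
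\]
We adopt the notion of transience of \cite{SS}.

\begin{definition}
The second-class particle is transient at $o$ if $\tau_R(\infty)<\infty$,
and recurrent at $o$ otherwise.
\end{definition}

Our first result is the criterion.

\begin{theorem}\label{criterion}
Let $p$ be translation-invariant on $\ZZ^d$, $d\ge1$, and let
$\rho\in(0,1)$. The second-class particle is transient if and only if the
random walk with rates
\[
p_\rho=(1-\rho)p+\rho p^*
\]
is transient. For $\rho\ne1/2$ this happens if and only if $X$ is
transient, and both equivalences hold at every site for every balanced $p$.
\end{theorem}

For example, if $d=1$ and $\sum|x|p(x)<\infty$, the Chung--Fuchs theorem
shows that the particle is transient exactly when
$(1-2\rho)\sum xp(x)\ne0$. The finite-range case of the ``if'' part is
Theorem 2.1 of \cite{SS}. If $p(\pm x)=c_\pm x^{-1-\alpha}$ for $x\ge1$,
with $c_+\ne c_-$ and $\rho\ne1/2$, the particle is transient for every
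$\alpha>0$. This includes $\alpha=1$, where there is no mean and $\bar p$
is recurrent. See \cite[Section 8]{Sp} for the random walk criteria.

The heart of the paper is the following estimate.

\begin{theorem}\label{comparison}
There is an absolute constant $C$ such that, for every balanced $p$ on a
countable set, every site $o$, every $\rho\ne1/2$ and every $t>0$,
\[
\frac1C\,\tau_X(t)\ \le\ \tau_R(t)\ \le\ \frac{C}{(1-2\rho)^2}\,\tau_X(t).
\]
The lower bound holds also for $\rho=1/2$.
\end{theorem}

Neither the dependence on $\rho$ in Theorem \ref{comparison} nor the use of
translation invariance at $\rho=1/2$ in Theorem \ref{criterion} can be
avoided.

\begin{proposition}\label{sharp}
{\rm (i)} There is $c_0>0$ such that for each $\rho\ne1/2$ some balanced
$p$ satisfies $\tau_X(\infty)<\infty$ and
$\tau_R(\infty)\ge c_0(1-2\rho)^{-2}\tau_X(\infty)$.

{\rm (ii)} There is a balanced $p$ for which the walk with rates
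$p_{1/2}=\bar p$ is recurrent, while the second-class particle at density
$1/2$ is transient at $o$.
\end{proposition}

As noted in \cite{SS}, a transient particle makes finitely many visits to
$o$ almost surely, because its jump rates are bounded. We do not prove that
a recurrent particle returns almost surely. Nor do we find the growth rate
of $\tau_R$ at $\rho=1/2$, which need not be that of the $p_\rho$-walk; see
the discussion in \cite{BGS}.

\vskip .3cm
Next we consider additive functionals. For a local function $f$ with
$E_\rho[f]=0$, let
\[
A_f(t)=\int_0^tf(\eta(s))\,ds,\qquad \sigma_t^2(f)=E_\rho[A_f(t)^2],\qquad
\sigma^2(f)=\lim_{t\to\infty}t^{-1}\sigma_t^2(f),
\]
when the limit exists. Stationarity and the triangle inequality give
$\sigma_{nt}(f)\le n\sigma_t(f)$ for integers $n\geq1$. By
(\ref{twopoint}),
$\sigma_t^2(\eta_o-\rho)=2\chi\int_0^t(t-s)\Pb^o[R(s)=o]\,ds$, and so
\begin{equation}\label{relation}
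\sigma_t^2(\eta_o-\rho)\le2\chi t\,\tau_R(t)\le\sigma_{2t}^2(\eta_o-\rho)
\le4\sigma_t^2(\eta_o-\rho).
\end{equation}
Thus for $\rho\ne1/2$ the occupation-time variance always has the exact
order $t\,\tau_X(t)$. For general $f$ we have the following.

\begin{theorem}\label{variance}
Let $f$ be a local mean-zero function.

{\rm (i)} If $p$ is balanced and the second-class particle is transient at
every site, then $\int_0^\infty|E_\rho[fT_tf]|\,dt<\infty$. In particular
$\sigma^2(f)$ exists and is finite.

{\rm (ii)} If $p$ is translation-invariant, $\bar p$ is irreducible and the
second-class particle is recurrent, then
$t^{-1}\sigma_t^2(\eta_0-\rho)\to\infty$ and
\[
\lim_{t\to\infty}\frac{\sigma_t^2(f)}{\sigma_t^2(\eta_0-\rho)}
=\Big(\frac{d}{d\theta}E_\theta[f]\Big|_{\theta=\rho}\Big)^2 .
\]
\end{theorem}

\begin{corollary}\label{invariance}
In case {\rm (i)}, the process $\alpha^{-1/2}A_f(\alpha t)$, $t\ge0$,
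converges weakly in $C[0,\infty)$ as $\alpha\to\infty$ to
$B(\sigma^2(f)t)$, where $B$ is standard Brownian motion.
\end{corollary}

In particular, the diffusive bound and the invariance principle of
\cite{SS} hold whenever $\rho\ne1/2$ and a single particle is transient.

\vskip .3cm
Theorem \ref{comparison} is proved in Section 3. Section 4 contains the
proofs of Theorems \ref{criterion} and \ref{variance} and of Corollary
\ref{invariance}. The two examples of Proposition \ref{sharp} are built in
Section 5. The letter $C$ denotes an absolute constant which may change
from line to line; subscripts show any dependence on parameters.

\section{Proof of the comparison bound Theorem \ref{comparison}}

\subsection{The second-class particle and the resolvent equation}

For $\lambda>0$ put
\[
G=\int_0^\infty e^{-\lambda s}\,\Pb^o[R(s)=o]\,ds,\qquad
g(x,y)=\int_0^\infty e^{-\lambda s}P^x[X(s)=y]\,ds,
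\]
and $g=g(o,o)$. From (\ref{relation}) and
$\sigma_{2nt}\le2n\sigma_t$ we get $\tau_R(nt)\le4n\tau_R(t)$. When
$\lambda=1/t$ we have $G=\int_0^\infty e^{-s}\tau_R(st)\,ds$, and hence
$e^{-1}\tau_R(t)\le G\le8\tau_R(t)$. The same bounds relate $g$ to
$\tau_X(t)$, since $\tau_X(nt)\le n\tau_X(t)$ by the Markov property. It
therefore suffices to prove
\begin{equation}\label{goal}
g/36\le G\le Cb^{-2}g\qquad\mbox{for all }\lambda>0 .
\end{equation}

Write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the inner product and norm of
$L^2(P_\rho)$. Let $\xi_x=(\eta_x-\rho)/\sqrt\chi$. The products
$\xi_I=\prod_{x\in I}\xi_x$ over finite sets $I$ form an orthonormal basis,
and we put $\hat F(I)=\la F,\xi_I\ra$. An {\it edge} is any unordered pair
$e=\{x,y\}$ of distinct sites. Define
\[
D_e(F)=\tfrac12\|F(\eta^{x,y})-F(\eta)\|^2
=\sum_{I\not\ni x,y}\big(\hat F(I\cup\{x\})-\hat F(I\cup\{y\})\big)^2
\]
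and $\cE(F)=\sum_e\bar p(e)D_e(F)$. For local $F$ we have
$\cE(F)=\la F,-LF\ra$. By Fatou's lemma, $\cE(F)\le\la F,-LF\ra$ on the
whole domain of $L$.

The object of study is
\[
U=(\lambda-L)^{-1}\xi_o=\int_0^\infty e^{-\lambda s}\,T_s\xi_o\,ds .
\]
It is bounded and has mean zero, and it is increasing by the basic
coupling. Let $\phi(x)=\hat U(\{x\})$. By (\ref{twopoint}), $\phi\ge0$ and
$\phi(o)=G$. Since $\la U,(\lambda-L)U\ra=\phi(o)$,
\begin{equation}\label{energy}
\lambda\|U\|^2+\cE(U)\le G .
\end{equation}

On $\ell^2(V)$, with inner product $(\cdot,\cdot)$, consider the bounded
operators
\[
\sS u(x)=\sum_y\bar p(x,y)(u(y)-u(x)),\qquad
\sA u(x)=\sum_ya(x,y)u(y),\qquad \sK=\lambda-\sS .
\]
Here $\sK$ is symmetric and positive, $\sA$ is antisymmetric, and $g(x,y)$
is the kernel of $(\sK-\sA)^{-1}$. With $|\nabla_eu|=|u(y)-u(x)|$, set
\[
\|u\|_\lambda^2=(u,\sK u)=\lambda\sum_xu(x)^2+\sum_e\bar p(e)|\nabla_eu|^2 .
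\]
Let $\Phi(x,y)=\hat U(\{x,y\})$ for $x\ne y$. As in the free-particle
comparisons of \cite{LQSY}, \cite{B}, we fill in the diagonal by averaging:
\[
\Phi(x,x)=\psi(x):=\frac1{c(x)}\sum_{y\neq x}\bar p(x,y)\Phi(x,y).
\]

\begin{lemma}\label{diag}
Let $\Delta=\sum_{x,y}\bar p(x,y)(\Phi(x,y)-\psi(x))^2$. Then
\[
\|\phi\|_\lambda^2\le G,\qquad \Delta\le4G,\qquad
\|\psi\|_\lambda^2\le8G,\qquad \sum_z\|\Phi(z,\cdot)\|_\lambda^2\le5G .
\]
\end{lemma}

{\it Proof.} The first bound is contained in (\ref{energy}). Writing a
variance as half a mean square difference,
\[
\Delta=\sum_{x,y,z\ {\rm distinct}}
\frac{\bar p(x,y)\bar p(x,z)}{2c(x)}\big(\Phi(x,y)-\Phi(x,z)\big)^2 .
\]
Add and subtract $\Phi(y,z)$ inside the square. By the symmetry between $y$
and $z$, and since $\bar p(x,y)\le c(x)$,
\[
\Delta\le2\sum_{x,z}\bar p(x,z)\sum_{y\ne x,z}
\big(\Phi(x,y)-\Phi(z,y)\big)^2\le4\cE(U).
\]
Comparing $\psi(x)$ and $\psi(y)$ with $\Phi(x,y)$ gives
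$\sum_e\bar p(e)|\nabla_e\psi|^2\le2\Delta$. Separating the terms with
$z\in e$ gives
$\sum_z\sum_e\bar p(e)|\nabla_e\Phi(z,\cdot)|^2\le\cE(U)+\Delta$. Finally,
$\sum_x\psi(x)^2\le\sum_{x\ne y}\Phi(x,y)^2\le2\|U\|^2$ by Jensen's
inequality. The lemma now follows from (\ref{energy}). \qed

\begin{lemma}\label{equation}
Let $W=b\phi-\sqrt\chi\,\psi$. Then $\|W\|_\lambda\le3\sqrt G$, and for all
$u\in\ell^2(V)$,
\[
|u(o)+(u,\sA W)|\le3\sqrt G\,\|u\|_\lambda .
\]
\end{lemma}

{\it Proof.} The first claim follows from Lemma \ref{diag} and
$\chi\le1/4$. For the second, start from
\[
L^*\eta_x=\sum_y\bar p(x,y)(\eta_y-\eta_x)
+\sum_ya(x,y)(\eta_x+\eta_y-2\eta_x\eta_y).
\]
The last bracket equals
$2\chi+b\sqrt\chi(\xi_x+\xi_y)-2\chi\xi_x\xi_y$, and $\sum_ya(x,y)=0$. So
the inner product of $(\lambda-L)U=\xi_o$ with $\xi_x$ reads
\begin{align*}
\delta_o(x)&=\sK\phi(x)-b\sA\phi(x)+2\sqrt\chi\sum_ya(x,y)\Phi(x,y)\\
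&=\sK\phi(x)-\sA W(x)+\sqrt\chi\sum_ya(x,y)q(x,y),
\end{align*}
where $q(x,y)=2\Phi(x,y)-\psi(x)-\psi(y)$. The function $q$ is symmetric,
and $\sum_e\bar p(e)q(e)^2\le2\Delta\le8G$. For finitely supported $u$ we
obtain
\[
u(o)+(u,\sA W)=(u,\sK\phi)
+\sqrt\chi\sum_{\{x,y\}}a(x,y)(u(x)-u(y))q(x,y).
\]
Since $|a|\le\bar p$, the right side is at most
$(1+\sqrt2)\sqrt G\|u\|_\lambda$ in absolute value. The bound extends to
$\ell^2(V)$ by continuity. \qed

\subsection{Auxiliary results}

The two lemmas of this subsection do not involve the dynamics. For a finite
set $\Lambda$ of $n$ sites and $F\in L^2(P_\rho)$, put
\[
Z_k=\sum_{I\subset\Lambda,\ |I|=k}\xi_I,\qquad
m_k(F,\Lambda)=\binom nk^{-1}\la F,Z_k\ra .
\]

\begin{lemma}\label{monotone}
Let $n\ge3$. Both functions $2nZ_1\pm\sqrt{n\chi}\,Z_2+\chi Z_3$ are
increasing. Consequently, for bounded increasing $F$,
\[
\sqrt\chi\,|m_2(F,\Lambda)|\le\frac6{\sqrt n}\,m_1(F,\Lambda)
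+\sqrt n\,|m_3(F,\Lambda)| .
\]
\end{lemma}

{\it Proof.} Fix $x\in\Lambda$ and let
$Y=\sum_{y\in\Lambda\setminus\{x\}}(\eta_y-\rho)$. The functions are affine
in $\xi_x$. Because $(\eta_y-\rho)^2=\chi+b(\eta_y-\rho)$, the coefficient
of $\xi_x$ is
\[
2n\pm\sqrt n\,Y+\tfrac12\big(Y^2-bY-(n-1)\chi\big)
\ \ge\ 2n-\tfrac12\big(\sqrt n+\tfrac12\big)^2-\tfrac n8\ >\ 0 .
\]
So they are increasing, and they have mean zero. Harris' inequality gives
$m_1\ge0$ and
$\sqrt{n\chi}\binom n2|m_2|\le2n^2m_1+\chi\binom n3m_3$. Divide by
$\sqrt n\binom n2$. \qed

Suppose $x$ and $y$ are joined by a self-avoiding path with edges
$e_1,\dots,e_j$. The transposition of $x$ and $y$ is a product of
transpositions along the path, each used at most twice, and each is an
isometry of $L^2(P_\rho)$. This gives the standard estimate
\begin{equation}\label{move}
D_{\{x,y\}}(F)\le4j\sum_{i=1}^jD_{e_i}(F).
\end{equation}
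Given a set $\cG$ of edges, call $\Lambda$ {\it connected} if any two of
its sites are joined within $\Lambda$ by edges of $\cG$. The next lemma is
a quantitative form of the fact, found in \cite{SX}, that functions of
degree at least three have finite $H_{-1}$ norm even in one dimension.

\begin{lemma}\label{three}
Let $\Lambda\subset\Lambda'$ be finite connected sets with
$|\Lambda|=n\ge k\ge3$. For $F\in L^2(P_\rho)$,
\[
|m_k(F,\Lambda)-m_k(F,\Lambda')|^2\le C_k\,n^{2-k}\sum_{e\in\cG}D_e(F).
\]
If $\Lambda$ is contained in arbitrarily large finite connected sets, the
same bound holds for $|m_k(F,\Lambda)|^2$.
\end{lemma}

{\it Proof.} Pass from $\Lambda_n=\Lambda$ to $\Lambda'$ through connected
sets $\Lambda_j$ of size $j$, adding one site at a time. Let
$\Lambda_{j+1}=\Lambda_j\cup\{x\}$. A uniform $k$-subset of $\Lambda_{j+1}$
contains $x$ with probability $k/(j+1)$. Hence
$m_k(F,\Lambda_{j+1})-m_k(F,\Lambda_j)$ is $k/(j+1)$ times the average of
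\[
\hat F(I\cup\{x\})-\hat F(I\cup\{y\})
\]
over $y\in\Lambda_j$ and $(k-1)$-subsets $I$ of $\Lambda_j\setminus\{y\}$.
For fixed $y$, the square of the average over $I$ is at most
$\binom{j-1}{k-1}^{-1}D_{\{x,y\}}(F)$. By (\ref{move}),
\[
|m_k(F,\Lambda_{j+1})-m_k(F,\Lambda_j)|
\le C_k\,j^{-k/2}\Big(\sum_{e\in\cG}D_e(F)\Big)^{1/2}.
\]
Sum over $j\ge n$. The last claim follows because
$|m_k(F,\Lambda')|^2\le\binom{|\Lambda'|}{k}^{-1}\|F\|^2$. \qed

\subsection{Proof of Theorem \ref{comparison}}

\subsubsection{Lower bound}

Let $v=g(\cdot,o)$ and $v^*=g(o,\cdot)$. Then
$(\sK-\sA)v=(\sK+\sA)v^*=\delta_o$ and
$\|v\|_\lambda^2=\|v^*\|_\lambda^2=g$. As is usual for non-reversible
chains (see \cite{GL}), take $u=(v+v^*)/2$. We have $u(o)=g$,
$\|u\|_\lambda\le\sqrt g$ and $\sA u=\sK(v-v^*)/2$. Thus
$|(u,\sA W)|\le\sqrt g\,\|W\|_\lambda$, and Lemma \ref{equation} gives
\begin{equation}\label{lower}
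g\le6\sqrt{gG}.
\end{equation}
This is the left half of (\ref{goal}), for every $\rho\in(0,1)$.

\subsubsection{Upper bound}

Let $b\ne0$ and $n=\lceil144/b^2\rceil$. Add new sites
$\partial_1,\partial_2,\dots$ to $V$, carrying independent Bernoulli
variables on which $U$ does not depend. Then $\hat U(I)=0$ whenever $I$
contains a new site. Extend $\Phi$, and all functions on $V$, by zero.

Run $X$ from $o$ until an independent exponential time $\zeta$ of rate
$\lambda$, and continue its path through $\partial_1,\partial_2,\dots$. Let
$\cG$ be the set of edges which this path crosses, and let $\Lambda$
consist of the first $n$ distinct sites it visits. Then $\Lambda$ is
connected, contains $o$, and lies in arbitrarily large connected sets.
Write $E$ for expectation over the path, and put
\[
m_k=m_k(U,\Lambda),\qquad \bar\psi=\frac1n\sum_{x\in\Lambda}\psi(x).
\]

Since $p$ is balanced, $g(o,x)$ is the resolvent kernel from $x$ to $o$ of
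the walk with rates $p^*$. Hence $g(o,x)\le g$. The expected number of
jumps from $x$ to $y$ before $\zeta$ is $g(o,x)p(x,y)$, and $X(\zeta)=x$
with probability $\lambda g(o,x)$. So an edge $e\subset V$ belongs to $\cG$
with probability at most $2g\bar p(e)$, and the edge $\{x,\partial_1\}$,
$x\in V$, with probability at most $\lambda g$. Therefore, for
$v\in\ell^2(V)$ and for $U_3=\sum_{|I|=3}\hat U(I)\xi_I$,
\begin{align}
E\sum_{e\in\cG}|\nabla_ev|^2&\le2g\|v\|_\lambda^2,\label{path1}\\
E\sum_{e\in\cG}D_e(U_3)&\le2g\,\cE(U_3)+3\lambda g\|U_3\|^2\le3gG .
\label{path3}
\end{align}

Two sites of $\Lambda$ are joined by fewer than $n$ edges of $\cG$. The
Schwarz inequality gives
\[
|G-m_1|^2\le n\sum_{e\in\cG}|\nabla_e\phi|^2
\]
and
\[
|\bar\psi-m_2|^2\le\frac1n\sum_{z\in\Lambda}\max_{y\in\Lambda}
|\Phi(z,z)-\Phi(z,y)|^2
\le\sum_{z\in V}\sum_{e\in\cG}|\nabla_e\Phi(z,\cdot)|^2 .
\]
Lemma \ref{three} gives $n\,m_3^2\le C\sum_{e\in\cG}D_e(U_3)$. Take
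expectations and use (\ref{path1}), (\ref{path3}) and Lemma \ref{diag}:
\begin{equation}\label{blocks}
E|G-m_1|\le\sqrt{2ngG},\qquad
E|\bar\psi-m_2|+\sqrt n\,E|m_3|\le C\sqrt{gG}.
\end{equation}

Next we average $W$ over $\Lambda$. For $x\in V$ let $w(x)$ be $1/n$ times
the probability that $x\in\Lambda$, so that $\sum_xw(x)\le1$. Put
$u(y)=\sum_xw(x)g(x,y)$. If $S_j$ is the time at which $X$ reaches its
$j$th distinct site, the strong Markov property gives
\[
u(y)=\frac1n\sum_{j=1}^nE\big[g(X(S_j),y);\,S_j<\zeta\big]\le g(o,y)\le g .
\]
Also $(\sK+\sA)u=w$, so $\|u\|_\lambda^2=(u,w)\le g$ and
$(w,W)=(u,\sK W)-(u,\sA W)$. Lemma \ref{equation} and (\ref{lower}) now
yield
\begin{equation}\label{averaged}
\big|E[\,bm_1-\sqrt\chi\,\bar\psi\,]\big|=|(w,W)|\le g+6\sqrt{gG}
\le12\sqrt{gG}.
\end{equation}

Apply Lemma \ref{monotone} to $U$, and combine it with (\ref{blocks}) and
(\ref{averaged}):
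\[
|b|\,E[m_1]\le\sqrt\chi\,E|m_2|+C\sqrt{gG}
\le\frac6{\sqrt n}E[m_1]+C\sqrt{gG}.
\]
Here $0\le m_1\le\|U\|$ and $6/\sqrt n\le|b|/2$. It follows that
$E[m_1]\le C|b|^{-1}\sqrt{gG}$. By the first bound in (\ref{blocks}),
$G\le C|b|^{-1}\sqrt{gG}$. This proves (\ref{goal}), and with it Theorem
\ref{comparison}. \qed

\section{Proofs of Theorems \ref{criterion}, \ref{variance}, and Corollary
\ref{invariance}}

We begin with two known lemmas. Their proofs are included because the
versions in \cite{S00} are stated for finite-range rates. Paths are ordered
coordinatewise at all times. Say that $Y'$ {\it dominates} $Y$ if both
$Y'+Y$ and $Y'-Y$ are increasing.

\begin{lemma}\label{assoc}
Let $Y,Y'$ be bounded functionals of the stationary path on $[0,t]$, and
let $H,H'$ be bounded functionals of the path on $[t,\infty)$. If $Y'$
dominates $Y$ and $H'$ dominates $H$, then $|\Cov(Y,H)|\le\Cov(Y',H')$. In
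particular, if $f,h$ are local mean-zero functions and $h$ dominates $f$,
then $|\la f,T_tf\ra|\le\la h,T_th\ra$ and $\sigma_t(f)\le\sigma_t(h)$.
\end{lemma}

{\it Proof.} Given $\eta(t)$, the past and the future are independent. The
conditional expectation of an increasing functional of either one is an
increasing function of $\eta(t)$, by the basic coupling for $p^*$ and for
$p$ respectively. So Harris' inequality shows that all four covariances
$\Cov(Y'\pm Y,H'\pm H)$ are non-negative. Add the two with equal signs, and
then the two with opposite signs. \qed

Write $f\in H_{-1}$ if, for some $K<\infty$, $\la f,F\ra^2\le K\cE(F)$ for
all $F\in L^2(P_\rho)$.

\begin{lemma}\label{hminus}
If $f\in H_{-1}$ is local, then $\sigma_t^2(f)=O(t)$.
\end{lemma}

{\it Proof.} Let $\lambda=1/t$ and $F=(\lambda-L)^{-1}f$. Since
$\cE(F)\le\la f,F\ra$, we have
$\lambda\|F\|^2+\la F,-LF\ra=\la f,F\ra\le K$. Also
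\[
A_f(t)=\lambda\int_0^tF(\eta(s))\,ds+F(\eta(0))-F(\eta(t))+M(t),
\]
where $M$ is a martingale with $E_\rho[M(t)^2]=2t\la F,-LF\ra$. Hence
$\sigma_t(f)\le(3+\sqrt2)\sqrt{Kt}$. \qed

\vskip .3cm
{\bf Proof of Theorem \ref{criterion}.}
As $p_\rho=\bar p+ba$, the analogue of $g$ for the $p_\rho$-walk is
\[
g_\rho=(\delta_o,(\sK-b\sA)^{-1}\delta_o)
=\big(\delta_o,(\sK+b^2\sA^*\sK^{-1}\sA)^{-1}\delta_o\big).
\]
The second form comes from taking the symmetric part of the inverse. The
same formula with $b=1$ gives $g$. Inversion reverses the order of positive
operators, so $g\le g_\rho\le b^{-2}g$ when $b\ne0$. Let
$\lambda\downarrow0$ and use (\ref{goal}). This proves all assertions for
$\rho\ne1/2$.

Now let $\rho=1/2$ and let $p$ be translation-invariant. By a time change
we may assume $\sum_xp(x)=1$. Let $d\theta$ be normalized Lebesgue measure
on the torus $[-\pi,\pi)^d$, and put
\[
\omega(\theta)=\sum_x\bar p(x)(1-\cos\theta\cdot x),\qquad
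\gamma(\mu)=\int\frac{d\theta}{\mu+\omega(\theta)} .
\]
Then $0<\omega\le2$ almost everywhere, and so $\gamma(\omega)\ge1/4$. Since
$\gamma(\lambda)=(\delta_0,\sK^{-1}\delta_0)$, the $\bar p$-walk is
transient exactly when $\gamma$ is bounded. In that case the second-class
particle is transient, because
$G^2=\phi(0)^2\le\gamma(\lambda)\|\phi\|_\lambda^2\le\gamma(\lambda)G$.

For the converse we first adapt the Fourier computation of \cite{B},
\cite{S06}. Denote Fourier transforms by a tilde. By Lemma \ref{diag} and
the symmetry of $\Phi$,
\[
\iint(\omega(\theta_1)+\omega(\theta_2))\,
|\tilde\Phi(\theta_1,\theta_2)|^2\,d\theta_1d\theta_2\le10G,
\]
while $\tilde\psi(\theta)=\int\tilde\Phi(\theta',\theta-\theta')\,d\theta'$.
The function $\sqrt\omega$ is subadditive, so
$\omega(\theta)+\omega(\theta')\le
3(\omega(\theta')+\omega(\theta-\theta'))$. The Schwarz inequality in
$\theta'$ then gives
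\[
\int\frac{|\tilde\psi|^2}{\gamma(\omega)}\,d\theta\le30G .
\]
The Fourier multiplier of $\sA$ has modulus
$|\sum_xa(x)\sin\theta\cdot x|\le\sqrt{2\omega(\theta)}$. As $W=-\psi/2$,
Lemma \ref{equation} implies
\[
u(0)^2\le CG\int(\lambda+\omega\gamma(\omega))\,|\tilde u|^2\,d\theta,
\qquad u\in\ell^2(\ZZ^d).
\]
Choose $\tilde u=(\lambda+\omega\gamma(\omega))^{-1}$, which is bounded,
real and even, and let $\lambda\downarrow0$. We obtain
\begin{equation}\label{dini}
\int\frac{d\theta}{\omega\gamma(\omega)}\le C\tau_R(\infty).
\end{equation}

Suppose the right side is finite. Choose $\delta>0$ so that the set
$\{\omega\le\delta\}$ contributes at most $1/2$ to the integral in
(\ref{dini}). For positive $\mu,s,s'$ we have
$s(\mu+s')\le(\mu+s)(s+s')$. Taking $s'=\omega(\theta')$ and integrating
shows that $s\gamma(s)/(\mu+s)\le\gamma(\mu)$. Therefore
\[
\gamma(\mu)\le\frac1\delta+\int_{\{\omega\le\delta\}}
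\frac{\omega\gamma(\omega)}{\mu+\omega}\,
\frac{d\theta}{\omega\gamma(\omega)}
\le\frac1\delta+\frac{\gamma(\mu)}2 .
\]
So $\gamma\le2/\delta$, and the $\bar p$-walk is transient. \qed

\vskip .3cm
{\bf Proof of Theorem \ref{variance}.}
(i) Let $f$ depend on the sites of the finite set $\Lambda$. For large $K$
the function $h=K\sum_{x\in\Lambda}\xi_x$ dominates $f$. By
(\ref{relation}) and the triangle inequality, $\sigma_t^2(h)=O(t)$. Now
\[
t^{-1}\sigma_t^2(h)=2\int_0^t(1-s/t)\la h,T_sh\ra\,ds
\]
and the integrand is non-negative. So $\la h,T_sh\ra$ is integrable on
$[0,\infty)$. By Lemma \ref{assoc}, so is $|\la f,T_sf\ra|$, and then
$\sigma^2(f)=2\int_0^\infty\la f,T_sf\ra\,ds$.

(ii) The first claim follows from (\ref{relation}). By irreducibility and
(\ref{move}), $\xi_I-\xi_{I'}\in H_{-1}$ whenever $|I|=|I'|$. Choose $z$
with $\bar p(z)>0$. Apply Lemma \ref{three} to the edges of the path
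$0,z,2z,\dots$, with $\Lambda$ its first $k$ sites. It shows that
$\xi_\Lambda\in H_{-1}$ for $k\geq3$, and hence that $\xi_I\in H_{-1}$
whenever $|I|\ge3$. Expanding $f$, we find
\[
f=\kappa(\eta_0-\rho)+\kappa'\xi_0\xi_z+f_0,\qquad f_0\in H_{-1},
\]
where $\kappa'$ is a constant and
$\kappa=\chi^{-1/2}\sum_x\hat f(\{x\})
=\frac d{d\theta}E_\theta[f]|_{\theta=\rho}$. By Lemma \ref{hminus} it
remains to show that $\sigma_t(\xi_0\xi_z)=o(\sigma_t(\xi_0))$.

Take any set of $n\ge3$ sites. By Lemma \ref{monotone}, $2nZ_1+\chi Z_3$
dominates $\sqrt{n\chi}\,Z_2$. Lemmas \ref{assoc} and \ref{hminus} give,
for fixed $n$,
\[
\sqrt{n\chi}\binom n2\sigma_t(\xi_0\xi_z)\le2n^2\sigma_t(\xi_0)+O(\sqrt t).
\]
Hence $\limsup_t\sigma_t(\xi_0\xi_z)/\sigma_t(\xi_0)\le6/\sqrt{n\chi}$. Let
$n\to\infty$. \qed

\vskip .3cm
{\bf Proof of Corollary \ref{invariance}.}
We follow the method of \cite{S00}, which rests on arguments of Newman
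\cite{N} and Newman and Wright \cite{NW}. Let $h$ be as in the preceding
proof, fix $m>0$, and put $Y_j=A_f(jm)-A_f((j-1)m)$. Define $Y_j'$ in the
same way from $h$. If $|\theta_j|\le\Theta$, the sine and cosine of a sum
of terms $\theta_jY_j$ are dominated by the corresponding sum of terms
$\Theta Y_j'$. Splitting off one factor at a time with Lemma \ref{assoc},
\begin{align*}
\Big|E_\rho\big[e^{i\sum_{j\le N}\theta_jY_j}\big]
-\prod_{j\le N}E_\rho\big[e^{i\theta_jY_j}\big]\Big|
&\le4\Theta^2\sum_{j<k\le N}\Cov(Y_j',Y_k')\\
&=2\Theta^2\big(\sigma_{Nm}^2(h)-N\sigma_m^2(h)\big).
\end{align*}
A fixed linear combination of the variables $\alpha^{-1/2}A_f(\alpha t_i)$,
$t_i\le t$, equals $\sum_{j\le N}\theta_jY_j$ up to a uniformly small
error, where $N=\lfloor\alpha t/m\rfloor$ and $\Theta=K\alpha^{-1/2}$ with
$K$ independent of $m$ and $\alpha$. As $\alpha\to\infty$, the right side
above tends to $2K^2t(\sigma^2(h)-\sigma_m^2(h)/m)$. By the central limit
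theorem, the product tends to the corresponding characteristic function for
Brownian motion with variance parameter $\sigma_m^2(f)/m$. Letting
$m\to\infty$ gives the convergence of finite-dimensional distributions.

For tightness we may assume that $f$ is increasing, since $2f=(h+f)-(h-f)$.
Let $S_k=A_f(k)$, and let $\nu$ be the first $k$ with $S_k\ge r$, where
$r>0$. By Lemma \ref{assoc},
\[
E_\rho[S_N-S_{\nu\wedge N}]
=\sum_{k<N}\Cov\big(1_{\{\nu\le k\}},S_{k+1}-S_k\big)\ge0 .
\]
So the probability $\pi$ of $\{\nu\le N\}$ satisfies
\[
r\pi\le E_\rho[S_N;\nu\le N]\le r\pi/2+E_\rho[S_N;S_N\ge r/2].
\]
The same argument applies to $-S_k$, where both functionals in the
covariance are decreasing. Hence the probability of
$\{\max_{k\le N}|S_k|\ge K\sqrt N\}$ is at most
\[
4K^{-2}E_\rho\big[S_N^2/N;\ |S_N|\ge K\sqrt N/2\big].
\]
The variables $S_N^2/N$ converge in law, and their means converge to the
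mean of the limit. They are therefore uniformly integrable, and the last
display is $o(K^{-2})$ as $K\to\infty$, uniformly in $N$. For stationary
increments this implies tightness of the rescaled polygonal paths
\cite[Theorem 8.4]{Bil}. As $f$ is bounded, the corollary follows. \qed

\section{Proof of Proposition \ref{sharp}}

We keep the notation of Section 3.

\subsection{The factor $(1-2\rho)^{-2}$}

The example is a discrete form of Taylor dispersion in a shear flow. Fix an
integer $N\ge\max\{2,b^{-4}\}$. On the ladder $(\ZZ/2N\ZZ)\times\{+,-\}$,
let $(x,\pm)$ jump to $(x\pm1,\pm)$ at rate $1$ and to $(x,\mp)$ at rate
$1/N$. Make $(N,+)$ the root of an infinite binary tree whose edges have
rate $1$ in both directions. These rates are balanced. Let $o=(0,+)$.

With probability at least $e^{-1}$ the first $N$ jumps of $X$ lead to the
root. With probability at least $1/4$ the walk then enters the tree and
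never comes back. Hence $\tau_X(\infty)\le4e$.

Take $\lambda=N^{-2}$. Let $u(x,\pm)=1-|x|/N$ for $|x|\le N$, and $u=0$ on
the tree. Then $\|u\|_\lambda^2\le6/N$. The function $\sA u$ is supported
on the ladder, is bounded by $1/N$, and takes opposite values at $(x,+)$
and $(x,-)$. Write $Q(v)=\sum_x(v(x,+)-v(x,-))^2$. Lemma \ref{equation}
gives
\begin{equation}\label{ladder}
1\le CN^{-1/2}\Big(\sqrt G+|b|\sqrt{Q(\phi)}+\sqrt{Q(\psi)}\Big).
\end{equation}
Since the rungs have rate $1/N$, $Q(\phi)\le NG$. To bound $Q(\psi)$, put
\[
\Gamma(x,y)=\Phi((x,+),(y,+))-\Phi((x,-),(y,-)).
\]
The last bound of Lemma \ref{diag} and the symmetry of $\Phi$ give
\[
\sum_{x,y}\Gamma(x,y)^2\le CNG,\qquad
\sum_{x,y}(\Gamma(x,y+1)-\Gamma(x,y))^2\le CG .
\]
Compare $\Gamma(x,x)$ with the average of $\Gamma(x,y)$ over
$x\le y<x+m$, where $m=\lceil\sqrt N\rceil$. This yields
\[
Q(\psi)=\sum_x\Gamma(x,x)^2\le C(N/m+m)G\le C\sqrt N\,G .
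\]
Now (\ref{ladder}) gives $1\le C(|b|+N^{-1/4})\sqrt G\le C|b|\sqrt G$. As
$\tau_R(\infty)\ge G$, part (i) follows. \qed

\subsection{Density $1/2$ without translation invariance}

Let $\rho=1/2$, so that $\xi_x=\pm1$. A {\it channel} of length $\ell$ is a
sequence of distinct sites, labelled $0,1,\dots,\ell$, such that
$p(i,i+1)=1$ and there are no other jumps into or out of
$1,\dots,\ell-1$. Its energy is
\[
D=\sum_{i=0}^{\ell-1}D_{\{i,i+1\}}(U)+\lambda\sum_{0<x<y<\ell}\Phi(x,y)^2 .
\]
The Schwarz inequality gives $(\phi(0)-\phi(\ell))^2\le\ell D$. The next
lemma shows that the interaction makes a long channel conduct better than
this. Its quadratic test function is in the spirit of \cite{LQSY}.

\begin{lemma}\label{channel}
For each $\delta>0$ there is $\ell_0(\delta)$, depending only on $\delta$,
such that $(\phi(0)-\phi(\ell))^2\le\delta\ell D$ whenever
$\ell\ge\ell_0(\delta)$ and $\lambda\le1/\ell_0(\delta)$.
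\end{lemma}

{\it Proof.} Fix $M\ge2$ and suppose $J=\ell-M\ge1$. Let
$\e=(\sum_{j=2}^M1/j)^{-1}$ and $k_r=\e\sum_{j=r+1}^M1/j$. Then $k_1=1$,
$k_M=0$ and $k_{r-1}-k_r=\e/r$. Put
\[
F=\sum_{x=1}^J\sum_{r=1}^{M-1}k_r\,\xi_x\xi_{x+r} .
\]
With $\nabla_iF=F(\eta^{i,i+1})-F(\eta)$, we have
\[
2L^*F=\sum_i\nabla_iF+{\mathcal B}F,\qquad
{\mathcal B}F=\tfrac12\sum_i(\xi_{i+1}-\xi_i)\nabla_iF .
\]
For $r\ge2$ let $\beta_{x,r}=\xi_x\xi_{x+1}\xi_{x+r}$ and
$d_{x,r}=\beta_{x,r}-\xi_x\xi_{x+r-1}\xi_{x+r}$. Using $\xi_i^2=1$, one
finds for $r\ge2$ that
\[
{\mathcal B}(\xi_x\xi_{x+r})
=\beta_{x-1,r+1}-\beta_{x,r+1}+d_{x,r+1}-d_{x,r}.
\]
For $r=1$ the same holds with $-d_{x,r}$ replaced by $\xi_x-\xi_{x+1}$.
Summing,
\[
\xi_1-\xi_{J+1}=2L^*F-\sum_i\nabla_iF
-\sum_{x=1}^J\sum_{r=2}^M\frac\e r\,d_{x,r}
-\sum_{r=1}^{M-1}k_r(\beta_{0,r+1}-\beta_{J,r+1}).
\]
We bound the inner product of $U$ with each of the four terms on the right.

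First, $\la F,\xi_o\ra=0$, so
$|\la L^*F,U\ra|=\lambda|\la F,U\ra|\le\sqrt{\lambda M\ell D}$.

Second, $|\la\nabla_iF,U\ra|^2\le D_{\{i,i+1\}}(F)D_{\{i,i+1\}}(U)$. Away
from the ends of the channel a move changes $\hat F$ by some
$k_{r-1}-k_r$, so
\[
\sum_iD_{\{i,i+1\}}(F)\le2\ell\sum_{r=2}^M(\e/r)^2+C_M\le2\e\ell+C_M .
\]
The second term thus contributes at most $\sqrt{(2\e\ell+C_M)D}$.

Third, $\la d_{x,r},U\ra$ is a sum of $r-2$ increments of
$\hat U(\{x,i,x+r\})$ in the middle point $i$. Different pairs $(x,r)$ use
different increments, so $\sum_{x,r}r^{-1}\la d_{x,r},U\ra^2\le D$. Since
$\sum_{x,r}\e^2/r\le\e\ell$, the third term contributes at most
$\sqrt{\e\ell D}$.

Fourth, $\la\beta_{0,r+1},U\ra$ is within $C_M\sqrt D$ of
$m_3(U,\{0,\dots,M\})$, by (\ref{move}). By Lemma \ref{three} it is then
within $C_M\sqrt D$ of $m_3(U,\{0,\dots,\ell\})$. The same is true of
$\la\beta_{J,r+1},U\ra$. So the fourth term contributes at most
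$C_M\sqrt D$.

Since also $|\phi(0)-\phi(1)|+|\phi(J+1)-\phi(\ell)|\le C_M\sqrt D$, we get
\[
(\phi(0)-\phi(\ell))^2\le\big(C(\e+\lambda M)\ell+C_M\big)D .
\]
Choose first $M$ and then $\ell_0$ large. \qed

To prove (ii), choose $1\le n_1<n_2<\cdots$ with
$2^{n_j}\ge\ell_0(j^{-2})$. Start from the binary tree with root $o$ and
rate $1$ in both directions along each edge. The $2^n$ edges between
generations $n-1$ and $n$ form level $n$. For every $j$, replace each edge
of level $n_j$ by two channels of length $2^{n_j}$, one in each direction.
The resulting rates are balanced.

For the conductances $\bar p$, level $n_j$ contains $2^{n_j}$ disjoint
cutsets separating $o$ from infinity, each of total conductance $2^{n_j}$.
The reciprocals of these conductances have infinite sum over all levels. By
the Nash-Williams criterion \cite[Chapter 2]{LP}, the $\bar p$-walk is
recurrent.

Now take $\lambda=2^{-N}$, and let $\phi_n$ be the average of $\phi$ over
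generation $n$ of the original tree. Then $\phi_0=G$ and
$\phi_N^2\le\lambda\sum_x\phi(x)^2\le G$. For an unmodified level $n$, let
$\e_n=2^{-n}$ and let $E_n$ be the sum of $D_e(U)$ over its edges. For
$n=n_j$, let $\e_n=j^{-2}$ and let $E_n$ be the sum of the energies of its
outward channels. Jensen's inequality and Lemma \ref{channel} give
$(\phi_n-\phi_{n-1})^2\le\e_nE_n$ for $1\le n\le N$. We have
$\sum_n\e_n\le3$, and $\sum_nE_n\le2G$ by (\ref{energy}). Hence
$G\le\sqrt G+\sqrt{6G}$, so $G\le12$ for every $N$. Letting $N\to\infty$
gives $\tau_R(\infty)\le12$. \qed

\end{document}
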